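\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}
\title{Flat bundles with holonomy in a real Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
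Let $G$ be a connected Lie group with no simple factor of type $\fe_{6(-26)}$ or $\fso(n,1)$, $n=5,9,11,13,\dots$. We prove that all flat principal $G$-bundles over finite $CW$-complexes are virtually trivial if and only if the derived group of $G$ has finite fundamental group and each simple factor is compact, complex, $\fsl(2,\R)$ or $\fso(7,1)$. At each odd prime we solve the corresponding problem for all connected Lie groups. The new obstructions come from projective spaces and quadrics in the reductions of Shimura varieties modulo primes. They show in particular that the theorem of Deligne and Sullivan on flat complex vector bundles fails for quaternionic vector bundles.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected Lie group and $X$ a connected $CW$-complex. A principal $G$-bundle over $X$ is {\sl flat} if it is associated with the universal cover of $X$ by a homomorphism $\pi_1(X)\to G$. It is {\sl virtually trivial} if it becomes trivial on a finite cover of $X$. We say that $G$ has property (VT) if every flat principal $G$-bundle over a finite $CW$-complex is virtually trivial. Chatterji, Mislin and Pittet \cite{CMP} raised the following question.

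\emph{Which connected Lie groups have property} (VT)?

Deligne and Sullivan \cite{DS} proved that $GL(n,\C)$ has it. The solvable case is due to Goldman and Hirsch \cite{GH} and Goldman \cite{Gol}. The main results of \cite{CMP} say that a complex or amenable group $G$, with radical $R$, has (VT) if and only if $[R,R]$ is simply connected. In particular, \emph{complex semisimple groups have} (VT), a fact we use throughout. For complex and amenable groups, real characteristic classes are the only obstruction. This is not so for $SL(2m+1,\R)$, by examples of Millson \cite{Millson} and Deligne \cite{Deligne} which rest on the congruence subgroup property.

To state our main result, we call the simple ideals of the Lie algebra of $G/R$ the {\sl simple factors} of $G$. Derived subgroups always carry their Lie group topology.

\begin{theo}\label{main}
Let $G$ be a connected Lie group, none of whose simple factors belongs to the list
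\begin{equation}\tag{$*$}\label{excluded}
\fso(5,1),\qquad \fso(n,1)\ \text{ with $n\geq 9$ odd},\qquad \fe_{6(-26)}.
\end{equation}
The following conditions are equivalent.
\begin{enumerate}
\item The group $G$ has property {\rm (VT)}.
\item The group $\pi_1([G,G])$ is finite, and each simple factor of $G$ is compact, complex, $\fsl(2,\R)$ or $\fso(7,1)$.
\end{enumerate}
\end{theo}

At odd primes no factor has to be excluded. Let $\ell$ be a prime. A map into a simply connected space $Y$ of finite type is {\sl $\ell$-trivial} if it becomes null-homotopic in the $\ell$-adic completion $\hat Y_\ell$. We say that $G$ has property (VT$_\ell$) if the classifying map of every flat principal $G$-bundle over a finite $CW$-complex becomes $\ell$-trivial on a finite cover. Clearly (VT) implies (VT$_\ell$).

\begin{theo}\label{odd}
Let $G$ be any connected Lie group and $\ell$ an odd prime. The following conditions are equivalent.
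\begin{enumerate}
\item The group $G$ has property {\rm (VT$_\ell$)}.
\item The group $\pi_1([G,G])$ is finite, and each simple factor of $G$ is compact, complex, or one of
\begin{gather*}
\fsl(2m+1,\R),\quad \fsl(m,\HH),\quad \fso(2m+1,1),\quad \fe_{6(-26)},\\
\fsu(n,1)\ \text{ with $n<\ell$},\qquad \fso(n,2)\ \text{ with $n<\ell$ odd}.
\end{gather*}
\end{enumerate}
\end{theo}

The proofs go as follows. We reduce to the case of a simply connected group with simple Lie algebra. Real characteristic classes then leave a short list of candidates. For these, a flat bundle is virtually pulled back from a compact homogeneous space, and the positive results follow from the homotopy theory of that space. The main work is to rule out the other candidates, such as $SL(3,\HH)$ and the universal cover of $SU(2,1)$. This requires torsion obstructions of high degree which survive in \emph{every} finite cover. They are supplied by the next result.

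\begin{theo}\label{hermitian}
Let $S$ be $SU(n,1)$ with $n\geq1$, or $Spin(n,2)$ with $n\geq3$ odd. Let $K$ be a maximal compact subgroup and $M=U/K$ the compact dual of $S/K$. There are a finite connected $CW$-complex $X$ and a map $f:X\to M$ with the following properties.
\begin{enumerate}
\item The principal $S$-bundle $f^*(U\times_KS)$ is flat.
\item For every finite cover $X'\to X$ and every simply connected $CW$-complex $Y$ of finite type, the induced map of homotopy sets $[M,Y]\to[X',Y]$ is injective.
\end{enumerate}
\end{theo}

The space $X$ is a finite cover of a Shimura variety attached to the field $\Q(\sqrt2)$. The map $f$ is obtained in the same way as Okun's tangential maps \cite{Okun}. For infinitely many primes $p$, the variety $M$ maps to the reduction of the Shimura variety modulo $p$. Being simply connected, it lifts to any given finite cover once $p$ is large, and \'etale homotopy theory turns the lift into an $\ell$-adic substitute for a section of $f$. The families of abelian varieties we use are built by the method of Moret-Bailly \cite{MB}. Such subvarieties of the supersingular locus are well known in arithmetic geometry; see Xiao and Zhu \cite{XZ} for a general theory. What we add is their application to flat bundles.

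A Levi subgroup of a complex, amenable or linear Lie group has finite center. Thus our first corollary extends the criterion of \cite{CMP}.

\begin{coro}\label{levi}
Let $G$ be as in Theorem \ref{main}, with Levi subgroups of finite center. Then $G$ has {\rm (VT)} if and only if $[R,R]$ is simply connected and each simple factor is compact, complex or $\fso(7,1)$.
\end{coro}

\begin{coro}\label{quat}
There is a flat quaternionic vector bundle of rank $3$ over a finite $CW$-complex which is trivial as a complex bundle, but is not stably trivial as a quaternionic bundle on any finite cover.
\end{coro}

We do not decide whether the simply connected groups with Lie algebra in \eqref{excluded} have (VT). This is all that remains of the question: we show in Section \ref{sec:proof} that an arbitrary connected $G$ has (VT) if and only if $\pi_1([G,G])$ is finite and the simply connected group of each simple factor has (VT). For the factors in \eqref{excluded}, only the prime $2$ is at issue.

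Section \ref{sec:herm} contains the proof of Theorem \ref{hermitian}, and Section \ref{sec:simple} treats simple groups. Theorems \ref{main} and \ref{odd} are proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:coro}.

\section{The Hermitian case}\label{sec:herm}

We begin with what we need about completions \cite{Sullivan}. Call a simply connected $CW$-complex {\sl $\ell$-finite} if its homotopy groups are finite $\ell$-groups, almost all zero. If $Y$ is simply connected of finite type, then $\pi_i(\hat Y_\ell)=\pi_i(Y)\otimes\Z_\ell$ and
\[
[T,\hat Y_\ell]=\varprojlim\,[T,Y_\alpha],
\]
where $Y\to Y_\alpha$ runs through the maps to $\ell$-finite spaces. If $Y$ is $2$-connected, it suffices to use $2$-connected $Y_\alpha$. A map $T\to T'$ inducing an isomorphism in mod $\ell$ cohomology induces a bijection on these homotopy sets.

\begin{lemma}[{\cite[Theorem 3.2]{Sullivan}}]\label{hasse}
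Two maps from a finite $CW$-complex to a simply connected $CW$-complex $Y$ of finite type are homotopic if they become homotopic in $\hat Y_\ell$ for every prime $\ell$.
\end{lemma}

Let $S$ be as in Theorem \ref{hermitian}. We use the standard Shimura datum $(\bG_0,h_0)$ whose derived group $\bS$ satisfies $\bS(\R)=S$, with its standard symplectic embedding $\bG_0\subset GSp(V)$ over $\Q$. It has the form $h_0(a+bi)=a+bJ$, with $J\in\bG_0(\Q)$ as follows.
\begin{itemize}
\item In the unitary case, $V=\Q(i)^{n+1}$ has the Hermitian form $\operatorname{diag}(1,\dots,1,-1)$, the group $\bG_0$ consists of the unitary similitudes, and $J=\operatorname{diag}(i,\dots,i,-i)$.
\item In the spin case, $V$ is the Clifford algebra of the rational quadratic form $\operatorname{diag}(1,\dots,1,-1,-1)$, the group $\bG_0=GSpin$ acts by left multiplication, and $J=e_{n+1}e_{n+2}$.
\end{itemize}
We take for $K$ the centralizer of $J$ in $S$ and put $\dim_\Q V=2r$.

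Over an algebraically closed field of characteristic different from $2$, consider the $\bS$-orbit of either eigenspace of $J$ in the Grassmannian of $r$-planes in $V$. In the unitary case, $V$ is the sum of the standard representation of $SL_{n+1}$ and its dual, and the orbit consists of the sums of a line and its annihilator. In the spin case, it consists of the spaces $zV$ with $z\neq0$ an isotropic vector. So the orbit is a projective space or a smooth quadric, of dimension $n$. Let $\cM$ be its split model over $\Z[1/2]$, so that $\cM(\C)=M$, and let $h$ be the hyperplane class. The tautological sub- and quotient bundles on the orbit have first Chern class
\begin{equation}\label{degree}
\pm d\,h,\qquad\text{where $d=2$, respectively $d=r/2$.}
\end{equation}
In the spin case this follows from $V/zV\cong zV\otimes\cO(1)$. Note that $d$ does not depend on the characteristic.

Now let $\bG$ be the subgroup of $\operatorname{Res}_{\Q(\sqrt2)/\Q}\bG_0$ on which the similitude factor lies in $\mathbb G_m$. It contains $\bG_0$, and it acts by similitudes of the trace form on $V\otimes\Q(\sqrt2)$. Thus $(\bG,h_0)$ is a Shimura datum of Hodge type. Choose a neat level which preserves a $\Z[\sqrt2]$-lattice and for which the Shimura variety is a closed subvariety of a fine moduli space of polarized abelian varieties \cite[Proposition 1.15]{Travaux}. The connected component through the point $x=[h_0,1]$ is
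\[
X_0=\Gamma\backslash(S/K\times S/K).
\]
Here $\Gamma\subset\bS(\Q(\sqrt2))$. Indeed, its elements have similitude factor $1$, and in the unitary case their determinants are roots of unity, hence trivial by neatness.

The inclusion $\Q(\sqrt2)\subset\R$ defines a flat $S$-bundle $P$ over $X_0$. The projection to the corresponding factor $S/K$ reduces its structure group to $K$. The Lie algebra of the universal abelian scheme splits into two bundles of rank $r$ under the endomorphism $\sqrt2$. Let $\cE$ be the one on which it acts as the positive number $\sqrt2$. As a complex vector bundle, $\cE$ is associated with our $K$-bundle and the representation $(V\otimes\R,J)$.

The variety $X_0$, the special point $x$, the abelian scheme with its endomorphism, and $\cE$ are defined over a number field $E\subset\C$. They extend over $O_E[1/N]$ for some even $N$. We denote the model of $X_0$ by $\cX$, and choose $N$ so that the closure of the Shimura variety in the moduli space is smooth, with $\cX$ as a connected component. For a prime $p$, let $\cO_p\subset\C$ be a strict Henselization of $\Z_{(p)}$, with residue field $k=\overline{\mathbb F}_p$. It contains $O_E[1/N]$ when $p$ is large.

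We shall use the following results of Kisin \cite[\S1.4, in particular Proposition 1.4.4]{Kisin}; see also \cite[\S1.1]{HP}. They hold at odd primes of hyperspecial level, hence for all large $p$. Let $W$ be the ring of Witt vectors of $k$, with Frobenius $\sigma$. Let $A$ be the abelian variety at a point of $\cX(k)$, and $(\Lambda,\varphi)$ its contravariant Dieudonn\'e module.
\begin{enumerate}
\item[(K1)] One can identify $\Lambda$ with the dual of the defining representation of $\bG$ over $W$, compatibly with the tensors defining $\bG$, among which we include $\sqrt2$. Then $\varphi=b\sigma$ with $b\in\bG(W)\upsilon(p)\bG(W)$, where $\upsilon$ is conjugate to the $\sigma$-twist of the inverse Hodge cocharacter.
\item[(K2)] Let $g\in\bG(W[1/p])$ satisfy $g^{-1}b\sigma(g)\in\bG(W)b\,\bG(W)$. Then the abelian variety $p$-isogenous to $A$ with Dieudonn\'e module $g\Lambda$, with the induced polarization, level structure and tensors, is the fiber at a $k$-point of the model of the Shimura variety.
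\end{enumerate}

\begin{lemma}\label{family}
For every sufficiently large prime $p\equiv3\pmod 8$ there is a morphism $j:\cM_k\to\cX_k$ with $c_1(j^*\cE)=\pm d\,h$.
\end{lemma}

\begin{proof}
Since $J$ is rational, the abelian variety at $x$ is isogenous to a power of the elliptic curve $\C/\Z[i]$. This curve is supersingular at $p$, and we may assume that the degree of the isogeny is prime to $p$. The Dieudonn\'e module of the reduction $A$ therefore satisfies $\varphi^2\Lambda=p\Lambda$.

The prime $p$ is inert in $\Q(\sqrt2)$. So the action of $\sqrt2$ gives a splitting $\Lambda=\Lambda_1\oplus\Lambda_2$ with $\varphi\Lambda_1\subset\Lambda_2$ and $\varphi\Lambda_2\subset\Lambda_1$. Accordingly $\bS\times\bS\subset\bG\subset\bG_0\times\bG_0$ over $W$, with $\sigma$ exchanging the factors, and $b=(b_1,b_2)$. Put
\[
\Lambda^+=p^{-1}\varphi\Lambda_2\oplus\Lambda_2 .
\]
Then
\[
\varphi\Lambda^+=p\varphi^{-1}\Lambda^+=\varphi\Lambda_2\oplus\Lambda_2\subset\Lambda\subset\Lambda^+ .
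\]
Hence $\Lambda^+$ is the Dieudonn\'e module of an abelian variety $B$ with an isogeny $B\to A$. The kernel of the Frobenius of $B$ is isomorphic to $\alpha_p^{2r}$, and has Dieudonn\'e module
\[
\Omega=\Lambda^+/\varphi\Lambda^+=p^{-1}\varphi\Lambda_2/\varphi\Lambda_2 .
\]
Up to a twist by an automorphism of $k$, the space $\Omega$ is dual to $\Lie B$. So $\sqrt2$ acts on $\Lie B$ by a scalar. Exchanging the indices $1$ and $2$ changes the sign of this scalar, so we may assume that it is the residue of the positive number $\sqrt2\in\cO_p$.

The group $\Sigma=b_1\bS(W)b_1^{-1}$, placed in the first factor, preserves $\varphi\Lambda_2$. It acts on $\Omega$ through its quotient $\bS(k)$. By (K1), and since $V$ is self-dual under $\bS$, we can identify $\Omega$ with $V$ over $k$ so that $\Lambda/\varphi\Lambda^+$ becomes a translate of an eigenspace of $J$. The $\Sigma$-orbit of this subspace is therefore $\cM_k$.

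Let $g\in\Sigma$. The element $g'=\varphi g\varphi^{-1}$ of the second factor preserves $\varphi^2\Lambda_2=p\Lambda_2$, so $g'\in\bS(W)$. It follows that
\begin{equation}\label{adlv}
g^{-1}b\sigma(g)=(g^{-1}b_1,\,g'b_2)\in b_1\bS(W)\times\bS(W)b_2\subset\bG(W)b\,\bG(W).
\end{equation}

The annihilators of the subspaces in the orbit form a subbundle of the trivial bundle $\Lie B$ over $\cM_k$. The $p$-operation on $\Lie B$ is zero, so this subbundle is the Lie algebra of a finite flat subgroup scheme $\mathcal H\subset\alpha_p^{2r}\times\cM_k$. Put
\[
\mathcal A=(B\times\cM_k)/\mathcal H .
\]
The closed fibers of $\mathcal A$ have the Dieudonn\'e modules $g\Lambda$, $g\in\Sigma$. Transport the level structure, the polarization and the endomorphism $\sqrt2$ from $A$ to $\mathcal A$. The last two are a priori quasi-isogenies. By \eqref{adlv} and (K2), they are isogenies on every closed fiber. This is a closed condition \cite[Proposition 2.9]{RZ} and $\cM_k$ is reduced, so they are isogenies.

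We obtain a morphism $j$ from $\cM_k$ to the moduli space. By (K2), it factors through the model of the Shimura variety, compatibly with the action of $\sqrt2$. Its image is connected and contains the reduction of $x$, so it lies in $\cX_k$.

Finally, the map $\Lie B/\Lie\mathcal H\to\Lie\mathcal A$ is injective on each fiber. It takes values in $j^*\cE$ by our choice of indices. Both $\Lie B/\Lie\mathcal H$ and $j^*\cE$ have rank $r$, so they are isomorphic, and \eqref{degree} gives the Chern class.
\end{proof}

\noindent{\bf Proof of Theorem \ref{hermitian}.}
The complex group $\bS(\C)$ has (VT). So $P\times_S\bS(\C)$ is trivial on some finite connected cover $X$ of $X_0$. As a complex algebraic variety, $X$ has the homotopy type of a finite complex. Since $U$ is a maximal compact subgroup of $\bS(\C)$, the map $X\to BK$ classifying the reduction of $P$ lifts to a map $f:X\to U/K=M$. This proves (1), and \eqref{degree} gives
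\begin{equation}\label{chern}
c_1(\cE)=\pm d\,f^*h\quad\text{in } H^2(X,\Z).
\end{equation}

Let $X'$ be a finite connected cover of $X$, let $f':X'\to M$ be the induced map, and fix a prime $\ell$. After enlarging $E$ and $N$, we have $X'=\cX'(\C)$ with $\cX'$ finite \'etale over $\cX$. We may also assume that $\ell$ divides $N$, and that the higher direct images of $\Z/\ell$ under $\cX'\to\operatorname{Spec}O_E[1/N]$ are locally constant \cite[Th.\ finitude]{SGA}.

Only now do we choose a prime $p\nmid N$ as in Lemma \ref{family}. The variety $\cM_k$ is simply connected, so $j$ lifts to a morphism $j'$ into $\cX'$. Consider
\[
\cX'_\C\longrightarrow\cX'_{\cO_p}\stackrel{j'}{\longleftarrow}\cM_k\longrightarrow\cM_{\cO_p}\longleftarrow\cM_\C .
\]
All arrows other than $j'$ induce isomorphisms in \'etale cohomology with coefficients $\Z/\ell$. For the first this follows from the choice of $N$, and for the last two from smooth and proper base change.

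Let $Y$ be simply connected of finite type. To a scheme $T$, with \'etale homotopy type $T_{\rm et}$, attach the set $\varprojlim[T_{\rm et},Y_\alpha]$. For a complex variety this set is $[T(\C),\hat Y_\ell]$, by the comparison theorem \cite[Theorem 12.9]{AM}. Isomorphisms in mod $\ell$ cohomology induce bijections of these sets, because each $Y_\alpha$ is a finite tower of principal fibrations with fibers $K(\Z/\ell,i)$; compare \cite[Theorem 4.3]{AM}. The diagram therefore yields maps
\[
\theta_Y:[X',\hat Y_\ell]\to[M,\hat Y_\ell],
\]
natural in $Y$. For $Y=K(\Z,2)$, this is the map induced on $H^2(-,\Z_\ell)$. It sends $c_1(\cE)$ to $\pm d\,h$ by Lemma \ref{family}.

Put $u=\theta_M(f'):M\to\hat M_\ell$. Naturality and \eqref{chern} give $d\,u^*h=\pm d\,h$. The cohomology of $M$ is torsion-free, so $u^*h=\pm h$. This cohomology is concentrated in the degrees $2i$ with $0\leq i\leq n$, where it has rank one and $h^i\neq0$. Hence $u^*=\pm1$ in each degree, and $u$ induces an isomorphism in mod $\ell$ cohomology.

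Suppose that $\beta,\gamma:M\to Y$ satisfy $\beta f'\simeq\gamma f'$. Applying $\theta_Y$ gives $\hat\beta_\ell u\simeq\hat\gamma_\ell u$, so $\beta$ and $\gamma$ become homotopic in $\hat Y_\ell$. The prime $\ell$ was arbitrary, and Lemma \ref{hasse} gives $\beta\simeq\gamma$.
\hfill$\square$

\section{Bundles with holonomy in a simple group}\label{sec:simple}

In this section $\fs$ is a real simple Lie algebra and $L$ the corresponding simply connected Lie group. Let $\bS$ be the simply connected real algebraic group with Lie algebra $\fs$. The group $S=\bS(\R)$ is connected and is covered by $L$. Choose maximal compact subgroups $K\subset S$ and $U\subset\bS(\C)$ with $K\subset U$. Put $K'=[K,K]$, with Lie algebra $\fk'$. The universal cover $\tilde K$ of $K'$ is a maximal compact subgroup of $L$. Let
\[
\kappa:U/K'\to BK'
\]
classify the bundle $U\to U/K'$. We shall be concerned with the following table.
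\[
\begin{array}{c|l|l}
 &\fs&U/K'\\ \hline
1&\text{compact}&\text{a point}\\
2&\text{complex}&(K\times K)/K\\
3&\fso(2m+1,1),\ m\geq2&Spin(2m+2)/Spin(2m+1)\\
4&\fsl(m,\HH),\ m\geq3&SU(2m)/Sp(m)\\
5&\fe_{6(-26)}&E_6/F_4\\
6&\fsl(2m+1,\R),\ m\geq1&SU(2m+1)/SO(2m+1)\\
7&\fsu(n,1),\ n\geq1&SU(n+1)/SU(n)\\
8&\fso(n,2),\ n\geq3\text{ odd}&Spin(n+2)/Spin(n)
\end{array}
\]
Recall that $\fso(3,1)$ is complex, $\fsl(2,\HH)=\fso(5,1)$ and $\fsl(2,\R)=\fsu(1,1)$. The covering $\tilde K\to K'$ has degree $2$ in line 6 and is an isomorphism in all other lines.

A non-zero real characteristic class of positive degree stays non-zero on finite covers. It prevents $\ell$-triviality for every $\ell$, since an integral class on a finite complex which vanishes with $\Z_\ell$ coefficients is torsion.

\begin{lemma}\label{real}
If $\fs$ is not in the table, then $L$ fails {\rm (VT$_\ell$)} for every prime $\ell$.
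\end{lemma}

\begin{proof}
We use the classical description of real characteristic classes of flat bundles; compare \cite{Milnor}. The adjoint group of $L$ has a cocompact lattice \cite{Borel}, and its preimage $\Gamma$ is a cocompact lattice in $L$. Write $I(-)$ for the algebra of invariant polynomials. The characteristic homomorphism factors as
\[
H^*(BL,\R)=I(\fk')\to H^*(\fs,\fk')\to H^*(B\Gamma,\R).
\]
The second map is injective, by averaging over $\Gamma\backslash L$. By H.~Cartan's theorem, the kernel of the first is the ideal generated by the restrictions of the elements of $I(\fs)$ of positive degree \cite[Chapter X]{GHV}. Real cohomology classes are detected on finite subcomplexes. So it suffices to show that $I(\fs)\to I(\fk')$ is not onto.

As $\fs$ is not complex, its quadratic invariants form a line. We may thus assume that $\fk'$ is simple or zero. By the classification of real forms, the following cases remain outside the table.
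\begin{itemize}
\item $\fsl(2m,\R)$, $\fso(2m,1)$ and $\fso(2m,2)$ with $m\geq3$. Here $\fk'=\fso(2m)$. Restricted invariants are $O(2m)$-invariant, and the Pfaffian is not.
\item $\mathfrak{sp}(2m,\R)$ with $m\geq3$, $\fso^*(2m)$ with $m\geq4$, and $\fe_{7(7)}$. Here $\fk'$ is $\fsu(m)$ or $\fsu(8)$. It has a cubic invariant, and $\fs$ has none.
\item $\fe_{7(-25)}$. Here $\fk'=\fe_6$ has an invariant of degree $5$, and $\fs$ has none.
\item $\fe_{6(6)}$, $\fe_{6(-14)}$, $\fe_{8(8)}$ and $\mathfrak f_{4(-20)}$. Here $\fk'$ has type $C_4$, $D_5$, $D_8$ or $B_4$. Its quartic invariants form a plane, and those of $\fs$ a line.\qedhere
\end{itemize}
\end{proof}

Part (2) of the next lemma is due to Harris \cite{Harris1,Harris2}.

\begin{lemma}\label{kappa}
The map $\kappa$ has the following properties.
\begin{enumerate}
\item It is null-homotopic if $\fs$ is compact, complex, $\fsl(2,\R)$ or $\fso(7,1)$.
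\item In lines $3$ to $6$, it is $\ell$-trivial for every odd $\ell$.
\item In line $7$ for any $\ell$, and in line $8$ for odd $\ell$, it is $\ell$-trivial if and only if $\ell>n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the compact and complex cases $U\to U/K'$ has an obvious section. For $\fsl(2,\R)$ the group $K'$ is trivial. For $\fso(7,1)$ the map $\kappa$ belongs to $\pi_7(BSpin(7))=\pi_6(Spin(7))=0$.

(2) Here $K'=K$ is the fixed group of an involution $\tau$ of $U$. The real cohomology of these four spaces $U/K$ embeds in that of $U$ as the exterior algebra on a space of primitive classes \cite[Chapter XI]{GHV}. These classes have odd degree, so the geodesic symmetry $\tau$ multiplies them by $-1$. The map
\[
q:U/K\to U/K,\qquad gK\mapsto g\tau(g)^{-1}K,
\]
therefore multiplies them by $2$, and its degree is a power of $2$. By Poincar\'e duality, $q$ induces an isomorphism in mod $\ell$ cohomology. But $q$ lifts to $U$, so $\kappa q$ is null-homotopic.

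(3) The space $U/K'$ is $S^{2n+1}$ in line 7. In line 8 it is the Stiefel manifold of $2$-frames in $\R^{n+2}$, which is equivalent to $S^{2n+1}$ at odd primes. At the primes in question we have
\[
\pi_{2n}(K')\otimes\Z_\ell\cong\Z_\ell/n!\,\Z_\ell,\qquad \pi_{2n}(U)\otimes\Z_\ell=0 .
\]
For unitary groups this is Bott's computation. For spin groups, write $n=2m+1$. At odd primes $Spin(2m+1)$ and $Sp(m)$ have the same homotopy groups \cite{Harris1}. The group $\pi_{4m+2}(Sp(m))$ is cyclic of order $n!$ or $2\cdot n!$, and $\pi_{4m+2}(Sp(m+1))=0$ \cite{MT}. The homotopy sequence of $U\to U/K'$ now shows that $\kappa$ corresponds to a generator of $\Z_\ell/n!\,\Z_\ell$.
\end{proof}

The remaining three lemmas are applications of Theorem \ref{hermitian}.

\begin{lemma}\label{cover}
Let $\fs$ be in line $7$ or $8$. If $\kappa$ is not $\ell$-trivial, then $L$ fails {\rm (VT$_\ell$)}.
\end{lemma}

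\begin{proof}
Take $f:X\to M$ from Theorem \ref{hermitian}. The space $\tilde M=U/K'$ is $2$-connected, so $\tilde M\to M$ is a principal circle bundle with Euler class $\pm h$. Let $Z\to X$ be its pull-back, with the induced map $\tilde f:Z\to\tilde M$. Since $K'=\tilde K\subset L$, the map $\kappa\tilde f$ classifies an $L$-bundle over the finite complex $Z$. This bundle covers a flat $S$-bundle, so it is flat.

We claim that every finite connected cover $Z'$ of $Z$ is pulled back from a cover of $X$. The circle fibration lifts to $Z'$, making it a circle bundle over a finite cover $X'$ of $X$. If its fibers cover those of $Z$ with degree $e$, then $f^*h$ becomes divisible by $e$ on $X'$. Theorem \ref{hermitian}(2) with $Y=K(\Z/e,2)$ forces $e=1$, which proves the claim.

By hypothesis there is a map from $BK'$ to a $2$-connected $\ell$-finite space $Y$ whose composite $\beta:\tilde M\to Y$ with $\kappa$ is essential. It suffices to show that $\beta$ stays essential on $Z'$. Let $\mathcal LY$ be the free loop space and put
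\[
Y^\sharp=(\mathcal LY\times ES^1)/S^1 .
\]
This space is simply connected of finite type. Restricting $\beta$ to orbits gives an equivariant map $\tilde M\to\mathcal LY$. Together with an equivariant map $\tilde M\to ES^1$, it defines $\beta^\sharp:M\to Y^\sharp$. A constant map $c:\tilde M\to Y$ defines $c^\sharp$ in the same way.

Suppose that $\beta$ becomes homotopic to $c$ on $Z'$. Then $\beta^\sharp$ and $c^\sharp$ become homotopic on $X'$, so $\beta^\sharp\simeq c^\sharp$ by Theorem \ref{hermitian}(2). Lift this homotopy along the circle bundle $\mathcal LY\times ES^1\to Y^\sharp$. The lift deforms $\tilde M\to\mathcal LY$ into the orbit of a constant loop, which is a point. Evaluating loops at $1$ shows that $\beta$ is null-homotopic, a contradiction.
\end{proof}

\begin{lemma}\label{slH}
For $m\geq3$ the group $SL(m,\HH)$ fails {\rm (VT)}.
\end{lemma}

\begin{proof}
On $\bigwedge^2\C^4$, the antilinear star operator of a Hermitian form of signature $(3,1)$ has square $-1$. It defines a homomorphism
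\[
SU(3,1)\to SL(3,\HH).
\]
Here $M=\C P^3$. Let $\lambda$ be the tautological line bundle. Under $K$ the representation splits into two inequivalent irreducible summands, exchanged by the star operator. Their associated bundles are $\lambda^\perp\otimes\lambda$ and $\bigwedge^2\lambda^\perp$. So the associated quaternionic bundle over $M$ is
\[
\xi=(\lambda^\perp\otimes\lambda)\otimes_\C\HH .
\]

We claim that $\xi$ is not stably trivial. Its reduced class is the restriction of
\[
\eta=(4\lambda-\lambda^2-3)\otimes_\C\HH\in\widetilde{KSp}(\C P^4).
\]
The complex class underlying $\eta$ is
\[
4(\lambda+\lambda^{-1})-(\lambda^2+\lambda^{-2})-6=-(\lambda+\lambda^{-1}-2)^2,
\]
with Chern character $-h^4$. If $\xi$ were stably trivial, $\eta$ would come from $\C P^4/\C P^3=S^8$. By Bott periodicity, the image of $\widetilde{KSp}(S^8)$ in $\widetilde{K}(S^8)$ has index $2$. The Chern character would then be an even multiple of $h^4$. This proves the claim.

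Take $f:X\to M$ from Theorem \ref{hermitian}. The bundle $f^*\xi\oplus\HH^{m-3}$ is flat, with holonomy in $SL(m,\HH)$. By part (2) of that theorem with $Y=BSp$, it is not stably trivial on any finite cover.
\end{proof}

The last case is a variant of the examples of Millson and Deligne, adapted to the universal cover.

\begin{lemma}\label{slR}
For $m\geq3$ the universal cover $L$ of $SL(m,\R)$ fails {\rm (VT)}.
\end{lemma}

\begin{proof}
Apply Theorem \ref{hermitian} to $SU(1,1)\cong SL(2,\R)\subset SL(m,\R)$. We get a flat $SL(m,\R)$-bundle over $X$ whose class $w_2=f^*h\bmod 2$ is non-zero on every finite cover. Pull the double cover $L\to SL(m,\R)$ back to a central extension $\Delta$ of $\pi_1(X)$, with kernel $\{1,z\}$. Every subgroup of finite index in $\Delta$ contains $z$. Otherwise the extension would virtually split, and $w_2$ would vanish on a finite cover.

Let $a$ be the dimension of a real spin representation of $\tilde K=Spin(m)$. Take a finite complex with fundamental group $\Delta$. Join it to $\R P^a$ by a cylinder which identifies a loop representing $z$ with the generator of $\pi_1(\R P^a)$. The resulting complex still has fundamental group $\Delta$, so it carries a flat $L$-bundle, and $\R P^a$ lifts to each of its finite covers. Since $z=-1\in Spin(m)$, the spinor bundle over $\R P^a$ is the sum of $a$ copies of the tautological line bundle. Its top Stiefel--Whitney class is non-zero.
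\end{proof}

\section{Proof of Theorems \ref{main} and \ref{odd}}\label{sec:proof}

Let $G$ be a connected Lie group. Write $G=\tilde G/D$, where $\tilde G$ is the universal cover and $D=\pi_1(G)$ is a finitely generated central subgroup. Let $\fs_i$ be the simple factors of $G$, and attach $L_i$, $S_i$, $K_i'$, $\tilde K_i$, $U_i$ and $\kappa_i$ to them as in Section \ref{sec:simple}. We have a Levi decomposition
\[
\tilde G=\tilde R\rtimes\prod L_i,
\]
where $\tilde R$ is contractible and torsion-free. Normal analytic subgroups of a simply connected Lie group are closed and simply connected. Hence $\tilde G/[\tilde G,\tilde G]$ is a vector group, and
\begin{equation}\label{pi1}
\pi_1([G,G])=D\cap[\tilde G,\tilde G],\qquad \pi_1([R,R])=D\cap[\tilde R,\tilde R].
\end{equation}
Two lemmas reduce the problem to the groups $L_i$. The use of a surface in the first one goes back to Goldman \cite{Gol}.

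\begin{lemma}\label{down}
If $G$ has {\rm (VT)}, or {\rm (VT$_\ell$)} for a prime $\ell$, then $\pi_1([G,G])$ is finite and each $L_i$ has the same property as $G$.
\end{lemma}

\begin{proof}
If $\pi_1([G,G])$ is infinite, then by \eqref{pi1} some $z\in D$ of infinite order is a product of commutators in $\tilde G$. Such an expression defines a flat $G$-bundle over a closed oriented surface, whose obstruction class is $\pm z\in\pi_1(G)$. This bundle has a non-zero real characteristic class, contrary to the hypothesis.

Next, the covering of the adjoint group $\bar L_i$ by $L_i$ factors through $G$. So for any flat $L_i$-bundle over a finite complex, the induced $\bar L_i$-bundle is trivial, respectively $\ell$-trivial, on a finite cover $X'$. A maximal compact subgroup of $\bar L_i$ has the form $(\tilde K_i\times T)/C$, with $T$ a torus and $C$ finite and central. Thus the map
\[
X'\to BL_i\simeq B\tilde K_i\to B(\tilde K_i\times T)
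\]
factors through $BC$. In the $\ell$-adic case, its composite with the completion factors through the classifying space of the $\ell$-part of $C$. A map to the classifying space of a finite group is null-homotopic on a finite cover. Projecting back to $B\tilde K_i$, or to its completion, finishes the proof.
\end{proof}

\begin{lemma}\label{lift}
Assume that $\pi_1([G,G])$ is finite. Let $D_0$ be the group of torsion elements of $D$ with trivial image in $\prod S_i$. Then every homomorphism from a finitely generated group $\pi$ to $G$ lifts to $\tilde G/D_0$ on a subgroup of finite index.
\end{lemma}

\begin{proof}
Pulling back $\tilde G\to G$ gives a finitely generated central extension $\tilde\pi$ of $\pi$ by $D$. Consider
\[
a:\tilde\pi\to\tilde G/[\tilde G,\tilde G].
\]
Its image is free abelian of finite rank. By \eqref{pi1}, the kernel of $a$ on $D$ is the torsion subgroup $D_{\rm tors}$. Choose a subgroup $B\subset a(\tilde\pi)$ such that $B\cap a(D)=0$ and $B+a(D)$ has finite index. Then $\Delta=a^{-1}(B)$ meets $D$ in $D_{\rm tors}$ and maps onto a subgroup of finite index in $\pi$. In particular, $\Delta$ is finitely generated.

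The image of $\Delta$ in the linear group $\prod S_i$ is residually finite, by Malcev's theorem. So some subgroup $\Delta'$ of finite index in $\Delta$ satisfies $\Delta'\cap D\subset D_0$. The image of $\Delta'$ in $\pi$ is the required subgroup.
\end{proof}

\noindent{\bf Proof of Theorems \ref{main} and \ref{odd}.}
We first prove $(1)\Rightarrow(2)$ in both theorems. By Lemmas \ref{down} and \ref{real}, the group $\pi_1([G,G])$ is finite and every $\fs_i$ is in the table. If $G$ has (VT$_\ell$) with $\ell$ odd, Lemmas \ref{kappa}(3) and \ref{cover} show that $n<\ell$ in lines 7 and 8. This is condition (2) of Theorem \ref{odd}.

Suppose that $G$ has (VT). The same two lemmas exclude line 7 with $n\geq2$, using $\ell=2$, and line 8, using $\ell=3$. Lemmas \ref{slH} and \ref{slR} exclude lines 4 and 6. What is left of the table consists of the compact and complex algebras, $\fsl(2,\R)$, $\fso(7,1)$ and the list \eqref{excluded}. This gives condition (2) of Theorem \ref{main}.

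For the converse, assume that $\pi_1([G,G])$ is finite and that every $\fs_i$ is in the table. Consider a flat $G$-bundle over a finite connected complex. By Lemma \ref{lift}, on a finite cover $X$ it is induced from a flat $G_0$-bundle, where $G_0=\tilde G/D_0$. The finite central group $D_0$ embeds in $\prod L_i$, hence in $\prod\tilde K_i$. As $\tilde R$ is contractible, we have $BG_0\simeq BK_0$ with $K_0=(\prod\tilde K_i)/D_0$. Consider the maps
\[
X\to BG_0\simeq BK_0\stackrel{\rho}{\longrightarrow}\prod BK_i'\longrightarrow\prod BU_i .
\]
The kernel of $K_0\to\prod K_i'$ is a finite $2$-group. So $\rho$ is an equivalence at all odd primes. It is a homotopy equivalence if no factor lies in line 6.

The whole composite classifies a flat bundle for the complex semisimple group $\prod\bS_i(\C)$. By \cite{CMP}, it is null-homotopic on a finite cover $X'$. The map $X'\to\prod BK_i'$ then factors through $\prod\kappa_i$. By Lemma \ref{kappa}, it is null-homotopic under condition (2) of Theorem \ref{main}, and $\ell$-trivial under condition (2) of Theorem \ref{odd}. The same therefore holds for $X'\to BG_0$, and for $X'\to BG$.
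\hfill$\square$

\medskip
We can now justify the reduction stated in the introduction, which allows factors from \eqref{excluded}. One direction is Lemma \ref{down}. Conversely, suppose that $\pi_1([G,G])$ is finite and that every $L_i$ has (VT). Then every $\fs_i$ is in the table and none is in line 6, so $D_0$ is trivial. Flat $G$-bundles over finite complexes thus virtually lift to flat $\tilde G$-bundles. The homomorphism $\tilde G\to\prod L_i$ is a homotopy equivalence, so these are virtually trivial. Moreover, for $\fs_i$ in \eqref{excluded}, the factorization through $\kappa_i$ and Lemmas \ref{kappa}(2) and \ref{hasse} show that $L_i$ has (VT) if and only if it has (VT$_2$).

\section{Proof of Corollaries \ref{levi} and \ref{quat}}\label{sec:coro}

We keep the notation of Section \ref{sec:proof}.

\begin{lemma}\label{radical}
Assume that every $L_i$ has finite center. Then $\pi_1([G,G])$ is finite if and only if $[R,R]$ is simply connected.
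\end{lemma}

\begin{proof}
The image of $D$ in $\prod L_i$ is central, so $D\cap\tilde R$ has finite index in $D$. Under $\prod L_i$, the vector group $\tilde R/[\tilde R,\tilde R]$ is the direct sum of its fixed subspace and of its non-trivial isotypic components. The group $D\cap\tilde R$ maps into the former, and $\tilde R\cap[\tilde G,\tilde G]$ into the sum of the latter. Hence
\[
D\cap\tilde R\cap[\tilde G,\tilde G]=D\cap[\tilde R,\tilde R].
\]
By \eqref{pi1}, the torsion-free group $\pi_1([R,R])$ has finite index in $\pi_1([G,G])$.
\end{proof}

\noindent{\bf Proof of Corollary \ref{levi}.}
Suppose that some $\fs_i$ is $\fsl(2,\R)$. The center of $L_i$ is infinite and has finite image in $G$. So $D\cap L_i\subset\pi_1([G,G])$ is infinite, and $G$ fails (VT). For all other factors allowed by Theorem \ref{main}(2), the group $L_i$ has finite center, and Lemma \ref{radical} applies.
\hfill$\square$

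\medskip
\noindent{\bf Proof of Corollary \ref{quat}.}
Take the flat bundle $f^*\xi$ from the proof of Lemma \ref{slH}. We saw that it is not stably trivial on any finite cover. The complex bundle underlying $\xi$ is $\bigwedge^2(\lambda^\perp\oplus\lambda)$, which is trivial.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AM} M. Artin and B. Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem{Borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963), 111--122.

\bibitem{CMP} I. Chatterji, G. Mislin and Ch. Pittet, \emph{Flat bundles with complex analytic holonomy}, arXiv:1308.1412.

\bibitem{Travaux} P. Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, Exp. 389, Lecture Notes in Math. 244, Springer, 1971.

\bibitem{SGA} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

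\bibitem{Deligne} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978), A203--A208.

\bibitem{DS} P. Deligne and D. Sullivan, \emph{Fibr\'es vectoriels complexes \`a groupe structural discret}, C. R. Acad. Sci. Paris 281 (1975), A1081--A1083.

\bibitem{Gol} W. Goldman, \emph{Flat bundles with solvable holonomy II. Obstruction theory}, Proc. Amer. Math. Soc. 83 (1981), 175--178.

\bibitem{GH} W. Goldman and M. Hirsch, \emph{Flat bundles with solvable holonomy}, Proc. Amer. Math. Soc. 82 (1981), 491--494.

\bibitem{GHV} W. Greub, S. Halperin and R. Vanstone, \emph{Connections, curvature, and cohomology}, Vol. III, Academic Press, 1976.

\bibitem{Harris1} B. Harris, \emph{On the homotopy groups of the classical groups}, Ann. of Math. 74 (1961), 407--413.

\bibitem{Harris2} B. Harris, \emph{Suspensions and characteristic maps for symmetric spaces}, Ann. of Math. 76 (1962), 295--305.

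\bibitem{HP} B. Howard and G. Pappas, \emph{Rapoport--Zink spaces for spinor groups}, Compos. Math. 153 (2017), 1050--1118.

\bibitem{Kisin} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017), 819--914.

\bibitem{Millson} J. Millson, \emph{Real vector bundles with discrete structure group}, Topology 18 (1979), 83--89.

\bibitem{Milnor} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. 58 (1983), 72--85.

\bibitem{MT} M. Mimura and H. Toda, \emph{Homotopy groups of symplectic groups}, J. Math. Kyoto Univ. 3 (1964), 251--273.

\bibitem{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbb P^1$}, Ast\'erisque 86 (1981), 109--140.

\bibitem{Okun} B. Okun, \emph{Nonzero degree tangential maps between dual symmetric spaces}, Algebr. Geom. Topol. 1 (2001), 709--718.

\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton University Press, 1996.

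\bibitem{Sullivan} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974), 1--79.

\bibitem{XZ} L. Xiao and X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\end{thebibliography}
\end{document}
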